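\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\ee}{\mathbf e}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ww}{\mathsf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\avg}{\operatorname{avg}}

\title[A Riemann hypothesis for rational maps]{A Riemann hypothesis for multipliers and holonomies of hyperbolic rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a hyperbolic rational map whose Julia set has dimension $\delta$. Under a geometric condition which holds on an open set of full measure, we show that the zeta functions of $f$, twisted by all characters of $S^1$, have altogether only finitely many zeros and poles in $\Re(s)\ge\delta/2+\eps$. This gives square root cancellation in smoothed counts of multipliers and holonomies, and an explicit error exponent in the prime orbit theorem. The main step is a fractal uncertainty principle in the plane with the optimal exponent.
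\end{abstract}
\maketitle

\section{Introduction}

The Riemann hypothesis asserts that primes can be counted with an error about the square root of the main term. This paper concerns the same assertion for the periodic orbits of a rational map.

Let $f$ be a hyperbolic rational map of degree $d\ge2$, with Julia set $J$ of Hausdorff dimension $\delta\in(0,2)$. Let $\mathcal P$ be the set of primitive periodic orbits in $J$. An orbit $\hat x$ has a multiplier $\lambda(\hat x)$ and a holonomy $\lambda_\theta(\hat x)=\lambda(\hat x)/|\lambda(\hat x)|$. For $\ell\in\Z$ put
\[
\zeta(s,\ell)=\prod_{\hat x\in\mathcal P}\bigl(1-\lambda_\theta(\hat x)^\ell|\lambda(\hat x)|^{-s}\bigr)^{-1}.
\]
The product converges for $\Re(s)>\delta$. By Ruelle's theory of analytic expanding maps \cite{R1,R2} it extends meromorphically to $\C$. When $J$ lies in no circle, Oh and Winter \cite{OW} proved that the simple pole of $\zeta(s,0)$ at $\delta$ is the only zero or pole in some half plane $\Re(s)\ge\delta-\eps_0$. They deduced a prime orbit theorem with a power saving. Their method gives no value for $\eps_0$. We show that, with finitely many exceptions, one can go all the way to $\delta/2$.

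Normalize so that $\infty\notin J$. Let $\alpha=(x_0,x_{-1},\dots)$ be a backward orbit in $J$, and let $g_n$ be the local inverse of $f^n$ taking $x_0$ to $x_{-n}$. Then
\[
\phi_\alpha=\lim_{n\to\infty}\,(g_n-x_{-n})/g_n'(x_0)
\]
is a coordinate near $x_0$; it is the affine coordinate on a leaf of the lamination of \cite{LM}. An arc through $x_0$ is \emph{$\alpha$-straight} if $\phi_\alpha$ maps it into a line. We call $f$ \emph{non-flat} if no arc is straight for two backward orbits with the same $x_0$ and different $x_{-1}$.

\begin{theorem}\label{zeta}
Let $f$ be hyperbolic and non-flat, and let $\eps>0$. There are only finitely many pairs $(s_j,\ell_j)$ with $\Re(s_j)\ge\delta/2+\eps$ such that $\zeta(\cdot,\ell_j)$ has a zero or a pole at $s_j$. Moreover, for $\Re(s)\ge\delta/2+\eps$ and $|s|+|\ell|$ large,
\[
|\zeta'(s,\ell)/\zeta(s,\ell)|\ll(|s|+|\ell|)^\delta .
\]
\end{theorem}

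Let $m_j$ be the order of the pole at $(s_j,\ell_j)$, taken negative for a zero. Write $\operatorname{Li}(t^s)=\int_2^tu^{s-1}\,du/\log u$.

\begin{theorem}\label{count}
Let $f$ and $\eps$ be as above, and let $\psi(u)=\sum_\ell\hat\psi(\ell)u^\ell\in C^3(S^1)$.
\begin{enumerate}
\item If $\Theta\in C_c^\infty(0,\infty)$ has Mellin transform $\tilde\Theta$, then
\[
\sum_{\hat x\in\mathcal P}\log|\lambda(\hat x)|\,\psi(\lambda_\theta(\hat x))\,\Theta\Bigl(\frac{|\lambda(\hat x)|}t\Bigr)
=\sum_jm_j\hat\psi(\ell_j)\tilde\Theta(s_j)t^{s_j}+O(t^{\delta/2+\eps}).
\]
\item With $\delta_*=\delta(2\delta+1)/(2\delta+2)$,
\[
\sum_{|\lambda(\hat x)|<t}\psi(\lambda_\theta(\hat x))=\sum_jm_j\hat\psi(\ell_j)\operatorname{Li}(t^{s_j})+O(t^{\delta_*+\eps}).
\]
\end{enumerate}
\end{theorem}

The pair $(\delta,0)$ gives the leading term. The formula for $\delta_*$ takes the value $3/4$ at $\delta=1$ and $5/3$ at $\delta=2$. These are the exponents obtained from the Laplacian for closed hyperbolic surfaces and $3$-manifolds; see \cite{Sa}.

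\begin{theorem}\label{generic}
For each $d\ge2$, the non-flat maps form an open subset of full measure in the space of hyperbolic rational maps of degree $d$. A polynomial $z^2+c$ is non-flat if it has an attracting cycle of multiplier $\rho\neq0$ with $\arg\rho\notin\pi\mathbb Q$.
\end{theorem}

Some hypothesis is needed in Theorem \ref{zeta}. If $J$ lies in a circle, then $f$ is flat and $\zeta(s,\ell)$ has a pole at $\delta$ for every even $\ell$. We do not locate the exceptional pairs, and we do not prove that poles accumulate on $\Re(s)=\delta/2$.

The line $\delta/2$ was conjectured by Jakobson and Naud \cite{JN} for convex cocompact hyperbolic surfaces. For progress in that setting see \cite{DZ,BD1,BD2,CD,So}. For $z^2+c$ with $c<-2$, Naud \cite{Na} obtained a zero free strip, and Fu \cite{Fu} reached the line $\Re(s)=1/2$ when $c<-3.75$. Christianson \cite{Ch} bounded the growth of the zeta function in vertical strips. We know of no explicit line in the literature for a Julia set not contained in a circle.

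\subsection{On the proof of Theorem \ref{zeta}}
As in \cite{DZ}, the spectral gap is deduced from a fractal uncertainty principle. Here it says that certain $N\times N$ matrices with unimodular entries have norm $N^{1/2+o(1)}$ (Theorem \ref{fup}). The steps are as follows.
\begin{enumerate}
\item The matrices factor across scales, as in \cite{DJ}. We measure them in a Schatten-type norm for which the factorization loses only a subexponential factor.
\item If the operator norm grows faster than $N^{1/2}$, the large singular vectors are delocalized. A fourth moment computation then gives a power gain in a product of two factors, on average over the frequency (Proposition \ref{gain}).
\item The factors applied earlier multiply the frequency by a derivative of an inverse branch. Non-flatness and the sum-product theorem make this derivative equidistributed (Proposition \ref{equi}).
\item So the gain occurs at every frequency, and the growth rate is strictly smaller than itself.
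\end{enumerate}
Turning a small gain into a sharp exponent follows the scheme of Shmerkin \cite{Sh}. Applying the sum-product theorem to derivatives is due to Bourgain and Dyatlov \cite{BD1}; it was done in the plane in \cite{LNP,Lec}. Lemma \ref{overlap} is a form of the transversality, or partial captivity, of Tsujii and Faure \cite{Ts,Fa}. Its proof is a dimension count in the spirit of \cite{Led,GS}. The telescoping argument in Section \ref{sec:zeta} adapts a lemma of Ruelle; see \cite{Na}.

\section{Inverse branches and transfer operators}

\subsection{Symbolic dynamics on the universal cover}
Let $f$ be hyperbolic and not conjugate to $z^{\pm d}$. Conjugate so that $\infty$ is an attracting periodic point. Let $\overline P$ be the closure of the postcritical set, and let $\pi:\D\to\Omega=\hat\C\setminus\overline P$ be the universal cover. As in \cite[Section 3]{OW}, there are holomorphic maps $g_1,\dots,g_d:\D\to\D$ such that the points $\pi g_i(z)$ are the $d$ preimages of $\pi(z)$. Derivatives on $\D$ are taken in the local coordinate $\pi$.

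For a word $w=w_1\cdots w_n$ put $g_w=g_{w_1}\circ\dots\circ g_{w_n}$. These maps contract exponentially on compact sets. They have a compact attractor $\Lambda=\bigcup_i g_i(\Lambda)$, and $\pi(\Lambda)=J$. Fix $o\in\Lambda$ and put $r_w=|g_w'(o)|$. By Koebe's theorem, on compact sets $|g_w'|\asymp r_w$ and all derivatives of $\log g_w'$ are bounded. Also $r_{vw}\asymp r_vr_w$, and Bowen's formula gives $\sum_{|w|=n}r_w^\delta\asymp1$. For real $m>0$ let
\[
\W_m=\{w:|\log r_w+m|\le B\},\qquad\text{so that}\quad\#\W_m\ll e^{\delta m}.
\]
The \emph{tolerance} $B$ is an arbitrary constant, which we may enlarge a bounded number of times. After doing so, each word in $\W_{m+m'}$ splits as a word of $\W_m$ followed by a word of $\W_{m'}$, in boundedly many ways. Implied constants and $o(m)$ terms may depend on $B$ and on the number of such splittings. Exponents never depend on $B$.

A \emph{past} is a left-infinite word $\alpha$. Put $\phi_\alpha=\lim(\pi g_w-\pi g_w(o))/g_w'(o)$, the limit being taken over the suffixes $w$ of $\alpha$. The $\phi_\alpha$ form a compact family of locally injective holomorphic functions on $\D$. Near $\Lambda$ they are affine functions of the coordinates in the introduction. For finite $w$ we write $\phi_w=\phi_{\cdots11w}$. The \emph{slopes} are $N_\alpha=\phi_\alpha''/\phi_\alpha'$ and $N_w=g_w''/g_w'$. The chain rule gives
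\begin{equation}\label{chain}
N_{\alpha w}=N_w+g_w'\cdot N_\alpha\circ g_w,\qquad
\phi_\alpha\circ g_w=\phi_\alpha(g_wo)+(\phi_\alpha\circ g_w)'(o)\,\phi_{\alpha w},
\end{equation}
and the first identity also holds for finite $\alpha$. If $G$ is holomorphic and bounded near $\Lambda$ and $w$ is long, then on compact sets, with derivatives,
\begin{equation}\label{taylor}
\phi_{\alpha w}=\phi_w+O(r_w),\qquad
G\circ g_w=G(g_wo)+G'(g_wo)g_w'(o)\phi_w+O(r_w^2).
\end{equation}

The maps $\pi g_w$ with $|w|$ fixed send a small disc about $o$ to disjoint sets. Hence:
\begin{equation}\label{pack}
\begin{minipage}{0.84\textwidth}
at most $O((\rho/\rho')^2)$ words of a given length with $\rho'\le r_w\le\rho$ have $g_wo$ in a given disc of radius $O(\rho)$.
\end{minipage}
\end{equation}
The $\phi_\alpha$ have bounded valence on compact sets. So only $O(m)$ words $y\in\W_m$ have $\phi_\alpha(g_yo)$ in a given disc of radius $O(e^{-m})$.

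\subsection{The two main estimates}
Write $\ee(z)=\exp(i\Re z)$. For $s\in\C$ and $\ell\in\Z$ put $\sigma=\Re s$, $\omega=\Im s+i\ell$ and $R=|\omega|$. Give an inverse branch $g$ the weight $\ww_g=|g'|^\sigma\ee(\omega\log g')$. Near $J$ the transfer operator is
\[
\LL W=\sum_g\ww_g\cdot W\circ g,
\]
the sum being over the local inverses of $f$. Put $\|W\|_R=\max_{j\le4}R^{-j}\sup|\nabla^jW|$.

\begin{theorem}\label{spec}
Let $f$ be non-flat and $\eps>0$. There are $R_0,c>0$ and $\rho_0<1$ such that, if $\delta/2+\eps\le\sigma\le3$ and $R\ge R_0$, then
\[
|\LL^nW|+R^{-1}|\nabla\LL^nW|\ll R^{\delta/2}\rho_0^n\|W\|_R
\]
within distance $c/R$ of $J$, for all $n\ge0$ and $W\in C_c^\infty(\C)$.
\end{theorem}

A \emph{Fourier matrix of scale $m$} is a matrix
\[
A(y,x)=\ee\bigl(\xi\,N_x(z)\,\phi_\alpha(g_yo)\bigr),\qquad x,y\in\W_m,
\]
where $z\in\Lambda$, $\alpha$ is a past, and the frequency $\xi\in\C$ satisfies $|\log|\xi|-m|\le B$.

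\begin{theorem}\label{fup}
If $f$ is non-flat, the Fourier matrices of scale $m$ satisfy $\|A\|\le e^{\delta m/2+o(m)}$, uniformly in $\xi,z,\alpha$.
\end{theorem}

The exponent is optimal, as one sees from the length of a single column.

\section{Non-flatness}

\subsection{Typical maps are non-flat}

\begin{proposition}\label{crit}
Let $f$ be hyperbolic, and suppose that:
\begin{enumerate}
\item[(a)] the critical points are simple, and $f^i(c)=f^j(c')$ for critical $c,c'$ only if $(c,i)=(c',j)$; for a polynomial we exempt the point $\infty$;
\item[(b)] some attracting cycle has a multiplier $\rho\ne0$ such that $\bar\rho^{\,k}\ne\rho'^{\,l}$ for all $k,l\ge1$ and all multipliers $\rho'$ of attracting cycles.
\end{enumerate}
Then $f$ is non-flat.
\end{proposition}

\begin{proof}
Suppose that backward orbits $\alpha,\beta$ with different first preimages share a straight arc. Put $\Psi=\phi_\alpha^{-1}$. After multiplying $\phi_\alpha$ and $\phi_\beta$ by constants, the germ $h=\phi_\beta\circ\Psi$ commutes with complex conjugation. The functional equation \eqref{chain} extends $\Psi$ to a meromorphic function on $\C$.

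The germs $\phi_\alpha,\phi_\beta$ continue along all paths in $\Omega$, together with the inverse branches that define them. So $h$ continues along all paths avoiding the closed countable set $E=\Psi^{-1}(\overline P)$. By symmetry it continues along all paths avoiding the conjugate set $E^*$. The monodromy theorem gives:
\[
(*)\quad\text{an isolated point of $E$ at which a continuation of $h$ branches lies in $E^*$.}
\]

Let $a$ be a point of the cycle in (b), let $a^-$ be its predecessor in the cycle, and let $c$ be a critical point attracted to the cycle. By (a), $a$ lies on no critical orbit. The monodromy of $f$ is transitive. So we can continue $\alpha,\beta$ to a base point $x$ near $a$ such that the first preimage $y$ on $\beta$ is near $a^-$. The first preimage on $\alpha$ is then near another point of $f^{-1}(a)$, and that point lies in $\Omega$. Hence the continuation $\Phi$ of $\phi_\alpha$ is univalent on a disc about $a$.

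We claim that the loops at $x$ which fix $\alpha$ act transitively on the descendants of $y$ in each level of the tree of preimages. Let $u$ be such a descendant, at level $k\ge1$. Let $v$ be a non-exempt critical value. Consider a loop $\gamma$ in the complement of $f^{-k}(\overline P)$ which runs from $u$ towards $v$, circles $v$ closely, and returns the same way.

By (a), the point $f^k(v)$ is isolated in $\overline P$. A backward orbit of it meets a critical point only if it passes through $v$ at level $k$, and then only at level $k+1$. So $f^k\circ\gamma$ fixes level $k$ and every backward orbit not passing through $u$. In particular it fixes $\alpha$. On the children of $u$ it acts by the monodromy of $f$ along $\gamma$. As $v$ and $\gamma$ vary, these permutations generate the monodromy group of $f$, which is transitive. The claim follows by induction on $k$.

Let $p_j\to a$ be the successive returns of the orbit of $c$ to a neighbourhood of $a$. Fix a large $j$. By the claim we can continue $\phi_\beta$, without changing $\Phi$, so that near $p_j$ its inverse branches follow this orbit back to $c$. As $c$ is simple and lies in $\Omega$, this continuation is a univalent function of $\sqrt{z-p_j}$. By $(*)$, $S(p_j)\in\overline P$, where $S=\Psi\circ\overline\Phi$ is antiholomorphic and non-constant.

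Thus $a'=S(a)$ is an accumulation point of $\overline P$, and so is an attracting periodic point. Let $\rho'$ be its multiplier. In a local coordinate centred at $a'$ we have $S(p_j)\sim C\bar\rho^{\,kj}$, for some $C\neq0$ and $k\ge1$. Near $a'$ the set $\overline P\setminus\{a'\}$ consists of finitely many orbits of the return map. So there is $i\ge1$ such that $S(p_j)$ and $S(p_{j+i})$ lie on the same orbit for infinitely many $j$. Their ratio tends to $\bar\rho^{\,ki}$. This is impossible if $\rho'=0$, and otherwise it forces $\bar\rho^{\,ki}=\rho'^{\,l}$ for some $l\ge1$, contradicting (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Suppose that flat maps converge to a hyperbolic map. Along a subsequence the base points, the backward orbits and the lines converge. The coordinates converge on discs of a fixed size, and the two first preimages stay apart. So the limit is flat. This proves openness.

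Condition (a) fails only on countably many proper analytic subsets. By quasiconformal deformation, attracting multipliers are locally non-constant holomorphic functions of $f$. For both facts see \cite{MS}. Each relation $\bar\rho^{\,k}=\rho'^{\,l}$ therefore holds on a null set.

For $z^2+c$ with $\rho\ne0$ the critical orbit is infinite, which gives (a). A relation $\bar\rho^{\,k}=\rho^l$ forces $k=l$ and $\rho^k\in\mathbb R$, which gives (b).
\end{proof}

\subsection{Two consequences of non-flatness}
From now on $f$ is non-flat.

\begin{lemma}\label{lines}
There is $k_0$ with the following property. Let $\alpha,\beta$ be pasts with different last letters, and let $L,L'$ be lines. The set of $z\in\Lambda$ such that $\phi_\alpha(z)$ is within $\rho$ of $L$ and $\phi_\beta(z)$ is within $\rho$ of $L'$ is covered by $O(1)$ discs of radius $O(\rho^{1/k_0})$.
\end{lemma}

\begin{proof}
It suffices to work near a point $z_0$ of the set. Move the lines by at most $\rho$ so that they pass through $\phi_\alpha(z_0)$ and $\phi_\beta(z_0)$. Parametrize $L$ by arc length $t$, starting from $\phi_\alpha(z_0)$. Let $F(t)$ be the signed distance from $\phi_\beta\phi_\alpha^{-1}(L(t))$ to $L'$.

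These functions $F$ extend holomorphically to a fixed disc, where they form a compact family. By non-flatness none of them vanishes identically. So on a smaller disc $|F(t)|\gg\prod_i|t-t_i|$, with at most $k_0$ factors. Each point of the set near $z_0$ is within $O(\rho)$ of a point $\phi_\alpha^{-1}(L(t))$ with $|F(t)|\ll\rho$.
\end{proof}

Non-flatness and \eqref{chain} also imply that $N_\alpha\not\equiv N_\beta$ whenever $\alpha\ne\beta$.

\begin{lemma}\label{overlap}
Uniformly in $z\in\Lambda$, at most $e^{o(m)}$ words $x\in\W_m$ have $N_x(z)$ in a given disc of radius $O(e^{-m})$.
\end{lemma}

\begin{proof}
For a two-sided sequence $a$ of letters put
\[
z(a)=\lim_k g_{a_0\cdots a_k}o,\qquad\alpha=\cdots a_{-2}a_{-1},\qquad\Xi(a)=N_\alpha(z(a)).
\]
Let $(Sa)_k=a_{k-1}$.

Suppose the lemma fails. Then there is $\eta_0>0$ such that, for arbitrarily large $n$, some $e^{\eta_0n}$ words of length $n$ lie in one such cluster. Choose $a_{-n}\cdots a_{-1}$ uniformly among them. Let $a_0a_1\cdots$ code $z$, and fix the remaining letters. By \eqref{chain}, $\Xi(S^ja)$ differs from a function of $a_{-j},\dots,a_{-1}$ by an amount exponentially small in $n-j$. By the chain rule for entropy,
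\[
\sum_{j<n}H(a_{-j-1}\mid a_{-j},\dots,a_{-1})\ge\eta_0n .
\]
Let $\mathbb P$ be a weak limit of the laws of $S^ja$, averaged over $0\le j<n$. It is shift invariant. By concavity of conditional entropy, $H_{\mathbb P}(a_{-1}\mid a_0,\dots,a_k,Q(\Xi))\ge\eta_0$ for every $k$ and every finite partition $Q$ of $\C$ with null boundaries. Hence
\[
F:=H(a_{-1}\mid\mathcal F)>0,\qquad\text{where }\mathcal F=\sigma(\Xi,a_0,a_1,\dots).
\]
Invariant sets are $\mathcal F$-measurable modulo null sets, so we may assume that $\mathbb P$ is ergodic. Let $h$ be its entropy and $\chi>0$ its Lyapunov exponent.

Let $\beta$ be a copy of $\alpha$, conditionally independent given $\mathcal F$. Write $\alpha_n,\beta_n$ for the suffixes of length $n$, and put $y_n=a_0\cdots a_{n-1}$. The shift of $\mathcal F$ is generated by $\mathcal F$ and $a_{-1}$. Therefore $H(\beta_n\mid a)=nF$. For the same reason, the ergodic theorem gives $\mathbb P(\beta_n=\alpha_n\mid a)=e^{-nF+o(n)}$. So $\alpha\ne\beta$ almost surely. Now
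\[
H(y_n,\alpha_n,\beta_n)\ge H(y_n)+H(\alpha_n\mid a_0,a_1,\dots)+H(\beta_n\mid a)\ge2nh+nF,
\]
whereas $H(\alpha_n,\beta_n)\le2nh+o(n)$. We obtain a contradiction by showing that $H(y_n\mid\alpha_n,\beta_n)=o(n)$.

The function $\Delta=N_\alpha-N_\beta$ vanishes at $z=z(a)$, to some finite order $k\ge1$. Given a small $\eta>0$, choose $K$ so that the following hold with probability at least $1-\eta$:
\begin{itemize}
\item $k\le K$ and $|\Delta^{(k)}(z)|\ge1/K$;
\item $r_{\alpha_n},r_{\beta_n},r_{y_n}\in[e^{-n(\chi+\eta)},e^{-n(\chi-\eta)}]$ for all $n\ge K$.
\end{itemize}
Take two such samples with the same $k,\alpha_n,\beta_n$, and mark the second by a tilde. By \eqref{chain}, $\Delta^{(k-1)}-\tilde\Delta^{(k-1)}=O_K(e^{-n(\chi-\eta)})$. Also $\tilde\Delta^{(k-1)}(\tilde z)=0$, and $\Delta^{(k-1)}$ has a simple zero at $z$. So if $z,\tilde z$ are closer than a constant depending on $K$, they are within $O_K(e^{-n(\chi-\eta)})$ of each other.

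By \eqref{pack}, on this event the pair $(\alpha_n,\beta_n)$ leaves $O_K(e^{4\eta n})$ choices for $y_n$. Thus $H(y_n\mid\alpha_n,\beta_n)\le(4+\log d)\eta n+O_K(1)$, and $\eta$ was arbitrary.
\end{proof}

\section{Non-concentration and equidistribution of derivatives}

Fix $\vt>0$. A \emph{source of length $j$} is a measure on $\W_m^j$ of the form
\[
q(y_1,\dots,y_j)=\prod_{l=1}^jq_l(s_l,y_l),\qquad0\le q_l\le e^{-\vt m},\quad\sum_yq_l(s,y)\le1 .
\]
Here the state $s_1$ is fixed, and $s_{l+1}$ is a function of $(l,s_l,y_l)$ taking at most $e^{5m}$ values. We call the $y_l$ \emph{blocks} and identify a tuple with its concatenation.

Prescribing one state writes $q$ as a sum of at most $e^{5m}$ products of two shorter sources. We call this a \emph{cut}. Throughout this section $z\in\Lambda$, $\alpha$ is a past, $m$ is large, and exponents depend only on $f$ and $\vt$.

Let $\Delta$ be a disc of radius $O(e^{-um})$. By \eqref{pack} and Lemma \ref{overlap},
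\begin{equation}\label{balls}
q\{\phi_\alpha(g_yz)\in\Delta\}\le e^{-\vt um+o(m)},\qquad q\{N_{\alpha y}(z)\in\Delta\}\le e^{-\vt um+o(m)}.
\end{equation}
The first bound holds for $j\ge u$ and the second for $j=u$.

\subsection{Non-concentration near lines}

\begin{lemma}\label{ncp}
There are $C,c>0$ such that, for a source of length $j$ and $e^{-jm}\le\rho\le1$, each of the following events has mass $\ll e^{Cm}\rho^c$:
\begin{enumerate}
\item $\phi_\alpha(g_yz)$ is within $\rho$ of a given line;
\item $\arg(\phi_\alpha\circ g_y)'(z)$ is within $\rho$ of a given angle modulo $\pi$;
\item $e^{jm}(\phi_\alpha\circ g_y)'(z)$ is within $\rho$ of a given line.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $\rho=e^{-tm}$, with $t\le j$ an integer larger than any given constant. In each case we make at most two cuts, so that $y=ab$ or $y=awb$ with independent parts, where $a$ has $u$ blocks. By Cauchy--Schwarz, the square of the mass is at most the mass of the event that the condition holds for two independent copies $a,\tilde a$, with the other parts shared.

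(1) Take $y=ab$ and $u=\lfloor t/(2k_0+1)\rfloor$. The pairs in which one of $a,\tilde a$ is a suffix of the other have mass $\ll e^{-\vt um}$. Otherwise $a=a_1w$ and $\tilde a=\tilde a_1w$, where $a_1,\tilde a_1$ end in different letters. By \eqref{chain}, both $\phi_{\alpha a_1}$ and $\phi_{\alpha\tilde a_1}$ send $g_{wb}z$ within $O(\rho e^{um})$ of lines independent of $b$. By Lemma \ref{lines}, $g_{wb}z$ lies in $O(1)$ discs of radius $O(e^{-2um})$. So $\phi_{\alpha a}(g_bz)$ lies in $O(1)$ discs of radius $O(e^{-um})$, and \eqref{balls} applies to $b$.

(2) Take $y=awb$ and $u=\lfloor t/4\rfloor$, where $w$ has $2u$ blocks. Put $F_a=(\phi_\alpha\circ g_a)'$. The argument of $F_a/F_{\tilde a}$ at $g_wg_bz$ is $O(\rho)$ modulo $\pi$. By \eqref{taylor},
\[
\Im\bigl[(N_{\alpha a}-N_{\alpha\tilde a})(g_wo)\,g_w'(o)\,\phi_w(g_bz)\bigr]=\mathrm{const}+O(e^{-4um}),
\]
with a constant independent of $b$. By \eqref{balls}, the first factor has modulus at least $e^{-um}$ outside mass $e^{-\vt um+o(m)}$. In that case $\phi_w(g_bz)$ is within $O(e^{-um})$ of a line, and (1) applies to $b$.

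(3) Take $y=awb$ and $u=\lfloor t/3\rfloor$, where $w$ has $u$ blocks, and fix $w$. The quantity in question is $D_1(a)D_2(b)+O(e^{-um})$. Here $D_1$ and $D_2$ have modulus $\asymp1$ and are constant multiples of $F_a(g_wo)$ and $(\phi_w\circ g_b)'(z)$.

So $D_2(b)$ is within $O(e^{-um})$ of two lines, whose angle is $\arg(D_1(a)/D_1(\tilde a))$ modulo $\pi$. By (2), this angle is at least $e^{-um/2}$ outside an acceptable mass. Then $D_2(b)$ lies in a disc of radius $O(e^{-um/2})$, and (2) applies to $b$.
\end{proof}

\subsection{Equidistribution}
We use the following complex version of Bourgain's theorem \cite{Bo}.

\begin{theorem}[{\cite[Theorem 2.1]{HS}; see also \cite{LNP}}]\label{sp}
For every $c>0$ there are $k\in\mathbb N$ and $\eps_1>0$ such that the following holds for $\tau\in\C$ with $|\tau|$ large. Let $\nu_1,\dots,\nu_k$ be measures of mass at most $1$ on $\{|z|\le|\tau|^{\eps_1}\}$. Suppose that each gives mass at most $|\tau|^{\eps_1}\rho^c$ to the $\rho$-neighbourhood of every line, for all $\rho\ge|\tau|^{-1}$. Then
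\[
\Bigl|\int\ee(\tau z_1\cdots z_k)\,d\nu_1\cdots d\nu_k\Bigr|\le|\tau|^{-\eps_1}.
\]
\end{theorem}

The cited theorem is stated for a single probability measure on a simple algebra, here $\C$. The form above follows after decreasing $\eps_1$: the bound is trivial if some mass is below $|\tau|^{-\eps_1}$, and otherwise we normalize and polarize.

If $y=w_0v_1w_1\cdots v_kw_k$, then the chain rule and \eqref{taylor} give
\begin{equation}\label{factor}
(\phi_\alpha\circ g_y)'(z)=\mathrm{const}\cdot\prod_{i=1}^k(\phi_{w_{i-1}}\circ g_{v_i})'(g_{w_i}o)\cdot\bigl(1+O(\max_i r_{w_i})\bigr),
\end{equation}
with a constant independent of the $v_i$. The same holds for $g_y'(z)$. For $\omega\in\mathbb R+i\Z$ put
\[
\hat q(\omega)=\sum_yq(y)\,\ee\bigl(\omega\log(\phi_\alpha\circ g_y)'(z)\bigr).
\]

\begin{lemma}\label{decay}
There is $T_0$ such that $|\hat q(\omega)|\ll e^{-11m}$ for every source of length $j$ and every $\omega$ with $e^{T_0m}\le|\omega|\le e^{jm}$.
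\end{lemma}

\begin{proof}
Take $k,\eps_1$ from Theorem \ref{sp}, for the exponent $c$ of Lemma \ref{ncp}. Let $T$ be a large multiple of $4$, and put $T_0=(4k+3)T$. Make $2k+2$ cuts, writing
\[
y=aMb,\qquad M=w_0v_1w_1\cdots v_kw_k .
\]
Here $a$ has $T/4$ blocks, and $v_i,w_i$ have $2T$ blocks each for $i\ge1$. The word $w_0$ has at least $2T$ blocks, their number being chosen so that $e^{(T-1)m}\ll|\omega|r_M\ll e^{Tm}$. The remainder $b$ has at least $T/4$ blocks.

Consider one of the resulting product measures. Apply H\"older's inequality in $M$ and Cauchy--Schwarz in $a$ and in $b$. By \eqref{taylor}, the fourth power of its contribution is at most $O(e^{-Tm})$ plus the modulus of the integral of
\[
\ee\Bigl(\omega\,(N_{\alpha a}-N_{\alpha\tilde a})(g_{w_0}o)\;g_M'(o)\;\bigl(\phi_{w_k}(g_bz)-\phi_{w_k}(g_{\tilde b}z)\bigr)\Bigr)
\]
over $a,\tilde a,M,b,\tilde b$. Fix the $w_i$. By \eqref{balls}, both differences have modulus at least $e^{-Tm/4}$ outside mass $e^{-\vt Tm/4+o(m)}$.

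Fix such $a,\tilde a,b,\tilde b$. By \eqref{factor} the phase is $\tau z_1\cdots z_k+O(e^{-Tm})$, where
\[
z_i=e^{2Tm}(\phi_{w_{i-1}}\circ g_{v_i})'(g_{w_i}o),\qquad e^{(T/2-1)m}\ll|\tau|\ll e^{Tm}.
\]
For large $T$, Lemma \ref{ncp}(3) shows that the laws of the $z_i$ satisfy the hypothesis of Theorem \ref{sp}. Altogether $|\hat q(\omega)|\ll e^{5(2k+2)m-c'Tm}$, with $c'>0$ independent of $T$. Take $T$ large.
\end{proof}

\begin{proposition}\label{equi}
There is $C_1$ such that for each integer $t\ge1$ there is $j(t)$ with the following property. For every source of length $j(t)$ and every disc $\Delta\subset\C/2\pi i\Z$ of radius $O(e^{-tm})$,
\[
q\{\log(\phi_\alpha\circ g_y)'(z)\in\Delta\}\ll e^{(C_1-2t)m}.
\]
\end{proposition}

\begin{proof}
A Fej\'er kernel bounds the mass by
\[
O(e^{-2tm})\int_{|\omega|\le e^{tm}}|\hat q(\omega)|\,d\omega,
\]
the integral being over $\mathbb R+i\Z$. The range $|\omega|\le e^{T_0m}$ contributes $O(e^{(2T_0-2t)m})$.

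For the other $\omega$, cut $y=w_0v_1w_1\cdots v_{2t}w_{2t}$, where each $v_i$ has $t$ blocks and each $w_i$ has $3t$ blocks. This defines $j(t)$. Fix the $w_i$. By \eqref{factor}, the sum over the $v_i$ is, up to a unimodular constant, a product of $2t$ sums as in Lemma \ref{decay}. Summing over the cuts before estimating the error in \eqref{factor}, that error totals $O(e^{-2tm})$. There are $4t$ cuts, so $|\hat q(\omega)|\ll e^{20tm-22tm}+e^{-2tm}$. Take $C_1=2T_0$.
\end{proof}

\section{Spectral bounds}

\subsection{Factorization}
Call a phase \emph{harmless} if it is a sum of boundedly many terms $F(x)G(y)$, with $F$ and $G$ bounded. Multiplying the entries of a matrix by $\ee$ of such a phase changes its operator and Schatten norms by a bounded factor. To see this, expand the exponential and apply each term as a pair of diagonal matrices.

Let $A$ be a Fourier matrix of scale $n_1+n_2$. Split $x=x_2x_1$ and $y=y_1y_2$, with $x_1,y_2\in\W_{n_1}$ and $x_2,y_1\in\W_{n_2}$. By \eqref{chain},
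\[
N_x(z)=U_1+U_2,\qquad\phi_\alpha(g_yo)=V_1+V_2,
\]
where
\begin{align*}
U_1&=N_{x_1}(z),&U_2&=g_{x_1}'(z)N_{x_2}(g_{x_1}z),\\
V_1&=\phi_\alpha(g_{y_1}o),&V_2&=(\phi_\alpha\circ g_{y_1})'(o)\,\phi_{\alpha y_1}(g_{y_2}o).
\end{align*}
The phase $\xi U_2V_2$ is harmless. After removing it, $A$ is a submatrix of a product of three operators, applied in this order:
\begin{enumerate}
\item for each fixed $x_1$, the Fourier matrix $\ee(\xi U_2V_1)$ of scale $n_2$, from $x_2$ to $y_1$;
\item the diagonal unitary matrix $\ee(\xi U_1V_1)$ on the pairs $(x_1,y_1)$;
\item for each fixed $y_1$, the Fourier matrix $\ee(\xi U_1V_2)$ of scale $n_1$, from $x_1$ to $y_2$.
\end{enumerate}
We call (1) and (3) \emph{layers}. Each entry of such a product is a single product of entries. So the operator norm and the maximal column length are both submultiplicative, whatever matrices are placed in the layers.

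Let $\Gamma$ be the supremum over all tolerances of $\limsup_{m\to\infty}m^{-1}\log\sup\|A\|$, where $A$ ranges over the Fourier matrices of scale $m$. Then $\Gamma\le\delta$. To prove Theorem \ref{fup}, we assume that
\[
\vt:=\Gamma-\delta/2>0
\]
and derive a contradiction. Note that $\vt\le1$. We write $\one_Z$ for the coordinate projection onto a set $Z$ of indices.

\begin{lemma}\label{local}
Let $A$ have scale $n$. Let $Z$ be the set of columns with $N_x(z)$ in a disc of radius $e^{-n/3}$. Let $Z'$ be the set of rows with $\phi_\alpha(g_yo)$ in such a disc. Then $\|A\one_Z\|$ and $\|\one_{Z'}A\|$ are at most $e^{(\Gamma-\vt/3+o(1))n}$.
\end{lemma}

\begin{proof}
Take $n_1=n/3$. By Lemma \ref{overlap}, $x_1$ takes $e^{o(n)}$ values on $Z$. For fixed $x_1$, the first layer has norm at most $e^{2\Gamma n/3+o(n)}$. The second layer is then a single column, of length $O(e^{\delta n/6})$. This gives the first bound. For the second, take $n_2=n/3$, use \eqref{pack}, and fix $y_1$.
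\end{proof}

\subsection{A Schatten-type norm}
Fix $p\ge30/\vt$, and let $\|\cdot\|_p$ be the Schatten norm. For a finite family $(A_\xi)$ of matrices with the same columns, define a norm $\nn$ by
\[
\nn((A_\xi))^p=\max_{S\ne\emptyset}\frac1{\#S}\avg_\xi\|A_\xi\one_S\|_p^p ,
\]
where $S$ ranges over sets of columns. A single matrix is a family with one member.

Define $\Gamma_p$ like $\Gamma$, using $\nn(A)$ in place of $\|A\|$. Then $\Gamma-\delta/p\le\Gamma_p\le\Gamma$.

Suppose that $\|P\|\le\mu$ and that the columns of $P$ have length at most $c$. Then $\nn(P)^p\le\mu^{p-2}c^2$. We call $\mu^{p-2}c^2$ a \emph{cost} of $P$. Costs multiply across layers, provided that the matrices within each layer share the same bounds $\mu,c$.

At scale $m$ put $\mu_0=e^{(\Gamma-\vt/10)m}$. Call a matrix \emph{small} if it has norm $O(m\mu_0)$ and columns of length $O(e^{\delta m/2})$. Since
\[
(p-2)(\Gamma-\vt/10)+\delta\le p\Gamma-3\le p\Gamma_p-1,
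\]
a small matrix has cost at most $e^{(p\Gamma_p-1+o(1))m}$.

\begin{lemma}\label{pieces}
A family $(A_\xi)$ of Fourier matrices of scale $m$ has a decomposition $A_\xi=\sum_\mu P_{\mu,\xi}$, over $O(m)$ values $\mu=\mu_0,2\mu_0,4\mu_0,\dots$, such that:
\begin{enumerate}
\item $\|P_{\mu,\xi}\|\ll m\mu$, and no column of $P_{\mu,\xi}$ is longer than the same column of $A_\xi$;
\item $\mu^{p-2}\avg_\xi\|P_{\mu,\xi}\delta_x\|^2\ll\nn((A_\xi))^p$ for every column $x$ and every $\mu>\mu_0$;
\item $\|P_{\mu,\xi}\one_Z\|\ll m\|A_\xi\one_Z\|$ and $\|\one_ZP_{\mu,\xi}\|\ll m\|\one_ZA_\xi\|$ for all $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a set $S$ of columns, split $A_\xi\one_S$ according to its singular values in $[0,\mu_0]$ and in the intervals $(\mu/2,\mu]$. Each part $Q_{\mu,\xi}$ is obtained from $A_\xi\one_S$ by an orthogonal projection, which can be placed on either side. Moreover
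\[
\sum_{x\in S}\sum_{\mu>\mu_0}\mu^{p-2}\avg_\xi\|Q_{\mu,\xi}\delta_x\|^2\le2^p\,\nn((A_\xi))^p\,\#S .
\]
So at least half of the columns in $S$ satisfy (2). Keep those columns of the $Q_{\mu,\xi}$, and repeat the procedure on the rest of $S$. Starting from all columns, this ends after $O(m)$ rounds. Add up the kept parts for each $\mu$.
\end{proof}

The piece with $\mu=\mu_0$ is small; we call the others \emph{large}. For a single matrix, every piece has cost at most $e^{(p\Gamma_p+o(1))m}$. The bounds giving this cost depend only on $\mu$, $m$ and the tolerance.

\subsection{A gain on average}
Fix a small constant $h>0$. Let $\mathcal G$ be the set of $\xi\in h\Z[i]$ with $|\log|\xi|-2n|\le B$, so that $\#\mathcal G\asymp e^{4n}$.

\begin{proposition}\label{gain}
Fix $z$ and $\alpha$, and let $A_\xi$ be the Fourier matrix of scale $2n$ and frequency $\xi$. Then
\[
\nn((A_\xi)_{\xi\in\mathcal G})^p\le e^{(2p\Gamma_p-\vt/3+o(1))n}.
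\]
\end{proposition}

\begin{proof}
It suffices to average over the grid points of one square of side $\asymp e^n$. Factor with $n_1=n_2=n$. In the two layers replace $\xi$ by the centre of the square; the change of phase is harmless. Now only the diagonal factor $D_\xi=\ee(\xi U_1V_1)$ depends on $\xi$.

Decompose every matrix in each layer by Lemma \ref{pieces}. This gives $O(n^2)$ terms. A term with a small layer has cost at most $e^{(2p\Gamma_p-1+o(1))n}$, which is acceptable.

Consider a term $P'D_\xi P''$ with two large layers. Let $\mu',c'$ and $\mu'',c''$ be their norm and column bounds. Fix a set $S$ of columns, and put $E_\xi=P'D_\xi P''\one_S$. Write $x,y$ for the intermediate indices $x_1,y_1$. Then
\[
P'^*P'=\bigoplus_yG_y,\qquad P''\one_SP''^*=\bigoplus_xH_x ,
\]
where $G_y$ acts on the index $x$ and $H_x$ on the index $y$. Put $u=U_1(\tilde x)-U_1(x)$ and $v=V_1(y)-V_1(\tilde y)$. Expanding the trace,
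\[
\|E_\xi\|_4^4=\sum_{x,\tilde x,y,\tilde y}G_y(x,\tilde x)H_{\tilde x}(y,\tilde y)G_{\tilde y}(\tilde x,x)H_x(\tilde y,y)\,\ee(\xi uv).
\]
We choose $h$ so that $h|uv|\le1$ always. The average of $\ee(\xi uv)$ over the square is then $\ll\min(1,e^{-n}|uv|^{-1})$. We apply the inequality $2|st|\le|s|^2+|t|^2$ and use the symmetry $(x,y)\leftrightarrow(\tilde x,\tilde y)$. This gives
\[
\avg_\xi\|E_\xi\|_4^4\ll\sum_{x,y}\sum_{\tilde x,\tilde y}|G_y(x,\tilde x)|^2|H_x(y,\tilde y)|^2\min(1,e^{-n}|uv|^{-1}).
\]
For any set $Z$ we have
\[
\sum_{\tilde x\in Z}|G_y(x,\tilde x)|^2\le c'^2\|P'_y\one_Z\|^2,\qquad
\sum_{\tilde y\in Z}|H_x(y,\tilde y)|^2\le H_x(y,y)\,\|\one_ZP''_x\|^2 .
\]
Also $\sum_{x,y}H_x(y,y)\le c''^2\#S$. So without the last factor the sum is at most $(\mu'\mu''c'c'')^2\#S$.

The terms with $|u|,|v|\ge e^{-n/3}$ gain a factor $e^{-n/3}$. For the terms with $|u|<e^{-n/3}$, or with $|v|<e^{-n/3}$, we use Lemmas \ref{local} and \ref{pieces}(3). Since $\mu',\mu''\ge e^{(\Gamma-\vt/10)n}$, these terms gain $e^{-2(\vt/3-\vt/10)n+o(n)}$. Both gains are at least $e^{-\vt n/3+o(n)}$.

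Finally $\|E_\xi\|_p^p\le(\mu'\mu'')^{p-4}\|E_\xi\|_4^4$. So $\avg_\xi\|E_\xi\|_p^p/\#S$ is at most the product of the two costs times $e^{-\vt n/3+o(n)}$.
\end{proof}

\subsection{Proof of Theorem \ref{fup}}
Take $C_1$ and $j(\cdot)$ from Proposition \ref{equi}, for our value of $\vt$. Choose an integer $D$ with $\vt D/3\ge C_1+6$. Put
\[
I=j(2D)+2D,\qquad L=I+2D,\qquad n=Dm .
\]
We show that every Fourier matrix $A$ of scale $Lm$ satisfies
\begin{equation}\label{goal}
\nn(A)^p\le e^{(p\Gamma_pL-1+o(1))m}.
\end{equation}
Since $L$ does not depend on the tolerance, this gives $\Gamma_p\le\Gamma_p-1/(pL)$, which is the desired contradiction.

\emph{Step 1: factoring and rounding.} Split $x=a_1\cdots a_I\bar x$ and $y=b_1\cdots b_I\bar y$, with $a_l,b_l\in\W_m$ and $\bar x,\bar y\in\W_{2n}$. Put $b=b_1\cdots b_I$, and let $b^-$ consist of its last $2D$ blocks. Put
\[
\sigma_l=(\phi_\alpha\circ g_{b_1\cdots b_{l-1}})'(o),\qquad\tau_l=g_{a_{l+1}\cdots a_I\bar x}'(z),\qquad z_l=g_{a_{l+1}\cdots a_I\bar x}z .
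\]
Iterating the factorization gives $I+1$ layers, separated by diagonal unitary matrices. For $l\le I$, layer $l$ goes from $a_l$ to $b_l$ and has phase
\[
\xi\tau_l\sigma_l\,N_{a_l}(z_l)\,\phi_{\alpha b_1\cdots b_{l-1}}(g_{b_l}o).
\]
The last layer goes from $\bar x$ to $\bar y$. It has scale $2n$, frequency $\xi\sigma_{I+1}$ and past $\alpha b$.

We now round the data in the layers, leaving the diagonal matrices unchanged. In layer $l\le I$, replace $\phi_{\alpha b_1\cdots b_{l-1}}$ by $\phi^{(l)}$, where $\phi^{(1)}=\phi_\alpha$ and $\phi^{(l)}=\phi_{b_{l-1}}$ for $l>1$. Replace $\sigma_l$ by $\tilde\sigma_l$, where $\tilde\sigma_1=1$ and $\tilde\sigma_{l+1}$ is a point of $e^{-(l+1)m}\Z[i]$ nearest to $\tilde\sigma_l\,(\phi^{(l)}\circ g_{b_l})'(o)$. Then $\tilde\sigma_l=\sigma_l(1+O(e^{-m}))$.

In the last layer, replace the frequency by a nearest point $\xi(b)\in\mathcal G$, and replace $\phi_{\alpha b}$ by $\phi_{b^-}$.

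Each change of phase is a bounded function of $x$ times a bounded function of $y$, and so is harmless. After rounding, layer $l\le I$ depends on $b_1,\dots,b_{l-1}$ only through the state $s_l=(\tilde\sigma_l,b_{l-1})$. This state takes $O(e^{(2+\delta)m})$ values, and $(s_l,b_l)$ determines $s_{l+1}$.

\emph{Step 2: the first $I$ layers.} Decompose each matrix in these layers by Lemma \ref{pieces}. From a large piece with column bound $c$, split off the entries of modulus greater than $ce^{-\vt m/2}$. The matrix split off has at most $e^{\vt m}$ nonzero entries in each column. By Lemma \ref{pieces}(3) its rows have length $O(me^{\delta m/2})$. By Cauchy--Schwarz its norm is $O(me^{(\delta+\vt)m/2})$, so it is small. What remains has the same bounds as before, up to a constant factor, and has entries at most $ce^{-\vt m/2}$. We still call it large.

This writes the product as a sum of $m^{O(1)}$ terms. Suppose that a term has a small layer. We then decompose each matrix of the last layer separately by Lemma \ref{pieces}. Multiplying costs gives the bound \eqref{goal} for this term.

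\emph{Step 3: the last layer.} Consider a term whose first $I$ layers $P_l$ are large, with column bounds $c_l$. For a fixed column $x$, the measure
\[
q_x(b)=\prod_{l\le I}|P_l(b_l,a_l)|^2/c_l^2
\]
is a source of length $I$.

For each $b^-$, apply Lemma \ref{pieces} to the \emph{family} of last layers indexed by $\xi'\in\mathcal G$. By Proposition \ref{gain}, its pieces $P_{\mu,\xi',b^-}$ satisfy
\begin{equation}\label{last}
\mu^{p-2}\avg_{\xi'\in\mathcal G}\|P_{\mu,\xi',b^-}\delta_{\bar x}\|^2\le e^{(2p\Gamma_p-\vt/3+o(1))n}
\end{equation}
for every $\bar x$. This includes the small piece. Fix $\mu$. Column $x$ of the full product has squared length
\[
\prod_{l\le I}c_l^2\cdot\sum_bq_x(b)\,\|P_{\mu,\xi(b),b^-}\delta_{\bar x}\|^2 .
\]

Cut the source before $b^-$, writing $b=b^+b^-$, and fix $b^-$. Then $\sigma_{I+1}$ is a constant multiple of $(\phi_\alpha\circ g_{b^+})'(g_{b^-}o)$. By Proposition \ref{equi} with $t=2D$, the words $b^+$ with a given value of $\xi(b)$ have mass $\ll e^{C_1m}/\#\mathcal G$. So the sum over $b$ is at most $O(e^{(5+C_1)m})$ times the largest of the averages in \eqref{last}. The cost of the product is therefore at most
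\[
e^{(p\Gamma_pL+5+C_1-\vt D/3+o(1))m}.
\]
By the choice of $D$ this is the bound \eqref{goal}. Summing over the terms completes the proof.\qed

\subsection{Proof of Theorem \ref{spec}}
Lift $\LL$ to $\D$, and write $\ww_x$ for the weight of $g_x$. Let $K\subset\D$ be a closed disc in a uniformizing coordinate, containing $\Lambda$ in its interior. Put $\mathcal C=\W_{\log R}$, with a tolerance such that every right-infinite word has a prefix in $\mathcal C$. Let $[u]$ be the norm of the function
\[
z\mapsto(u(g_vz))_{v\in\mathcal C}
\]
in $C^4(K;\ell^2(\mathcal C))$. Then $|u|+R^{-1}|\nabla u|\ll[u]$ within distance $c/R$ of $\Lambda$.

Fix a large $m$. Let $\mathcal X$ be the set of words $x$ with $r_x\le e^{-m}$ that have no proper suffix with this property. Every word is uniquely of the form $x_0x_k\cdots x_1$, where $x_1,\dots,x_k\in\mathcal X$ and $x_0$ has no suffix in $\mathcal X$. There are finitely many such $x_0$. So, as formal power series in $t$,
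\[
\sum_nt^n\LL^n=\sum_k\mathcal M^k\mathcal R,
\]
where
\[
\mathcal Mu=\sum_{x\in\mathcal X}t^{|x|}\ww_x\,u\circ g_x,\qquad\mathcal Ru=\sum_{x_0}t^{|x_0|}\ww_{x_0}\,u\circ g_{x_0}.
\]
Choose $t_0>1$, independent of $m$, such that $t_0^{|x|}r_x^\sigma\ll e^{-(\delta+\eps)m/2}$ for $x\in\mathcal X$. Let $|t|=t_0$. We have $[\mathcal R(W\circ\pi)]\ll_mR^{\delta/2}\|W\|_R$. By Cauchy's estimate in $t$, it suffices to show that $[\mathcal Mu]\le\frac12[u]$ when $m$, and then $R$, are large.

Split each $v\in\mathcal C$ as $wy$, with $r_y\asymp e^{-m}$. Choose the constants so that each word $xw$ with $x\in\mathcal X$ extends a word of $\mathcal C$ by a word $v'$ of bounded length with $g_{v'}K\subset K$. Then $F=(u\circ g_{xw})_{x,w}$ has norm $\ll[u]$ in $C^4(K;\ell^2)$, uniformly in $m$. We have
\[
\mathcal Mu(g_{wy}z)=\sum_xt^{|x|}\ww_x(g_wg_yz)\,F_{x,w}(g_yz).
\]
By \eqref{taylor}, in $C^4(K)$,
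\[
\ww_x(g_wg_yz)=\ww_x(g_wo)\,T_{w,z}(y,x)\,(1+O_m(R^{-1})),
\]
where
\[
T_{w,z}(y,x)=\ee\bigl(\omega g_w'(o)N_x(g_wo)\phi_w(g_yz)\bigr).
\]
The error term is negligible for large $R$. The matrix $T_{w,o}$ is part of a Fourier matrix of scale $m$. Changing $o$ to $z$ adds a harmless phase. Differentiating in $z$ multiplies the entries by sums of products of a bounded function of $x$ and a bounded function of $y$. By Theorem \ref{fup}, $T_{w,z}$ and its first four derivatives have norm at most $e^{\delta m/2+o(m)}$.

The derivatives of $F(g_yz)$ are combinations of the $(\nabla^jF)(g_yz)$, with coefficients $O(e^{-jm})$. For $j\ge2$ we use Cauchy--Schwarz in $x$ and sum trivially over $y$. This loses $O(e^{\delta m})$, which the coefficient absorbs.

For $j\le1$, extend $\nabla^jF$ to a periodic $\ell^2$-valued function of class $C^3$. The norms of its Fourier coefficients have sum $\ll[u]$. Each Fourier mode is a vector in $\ell^2(x,w)$ times a unimodular function of $y$. So the bound for $T_{w,z}$ applies to it, for each $w$ separately. Altogether
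\[
[\mathcal Mu]\le\bigl(e^{-\eps m/2+o(m)}+O_m(R^{-1})\bigr)[u],
\]
as required.\qed

\section{Zeta functions and counting estimates}\label{sec:zeta}

For $\Re s>\delta$ we have $\log\zeta(s,\ell)=\sum_nZ_n/n$. Here $Z_n$ is the sum of $\ww_g(x)$ over the fixed points $x\in J$ of $f^n$, and $g$ is the local inverse of $f^n$ fixing $x$.

\begin{proposition}\label{trace}
In the range of Theorem \ref{spec}, $|Z_n|\ll R^\delta\rho_1^n$ for some $\rho_1<1$.
\end{proposition}

\begin{proof}
Choose $r_0$ so that all inverse branches of all iterates are defined, with bounded distortion, on the discs of radius $r_0$ centred on $J$. Cover $J$ by finitely many discs $B_i$ of much smaller radius, with centres $y_i\in J$. Choose $\chi_i\in C_c^\infty(B_i)$ with $\sum_i\chi_i=1$ on $J$. Let $G_j(i)$ be the set of inverse branches of $f^j$ on $D(y_i,r_0)$, and put $r_g=|g'(y_i)|$. For $0\le j\le n$ define
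\[
Y_j=\sum_i\sum_{g\in G_j(i)}\LL^{n-j}(\chi_i\ww_g)(gy_i),\qquad
S_j=\sum_i\sum_{g\in G_j(i)}r_g^\sigma\min(1,Rr_g).
\]
Theorem \ref{spec} gives $Y_0\ll R^{\delta/2}\rho_0^n$.

Let $g\in G_j(i)$, and let $k\in G_1(i')$ be such that $k(B_{i'})$ meets $B_i$. Put $W=\chi_{i'}\,(\chi_i\circ k)\,\ww_{g\circ k}$, so that $\|W\|_R\ll r_g^\sigma$. On $J$, summing $W$ over $(i',k)$ gives $\LL(\chi_i\ww_g)$. Summing it over $i$, with $i'$ and the branch $g\circ k$ fixed, gives $\chi_{i'}\ww_{g\circ k}$. Therefore
\[
Y_{j+1}-Y_j=\sum_{i,g,i',k}\bigl(\LL^{n-j-1}W(gky_{i'})-\LL^{n-j-1}W(gy_i)\bigr).
\]
The two points lie in $J$, at distance $O(r_g)$ from each other. So Theorem \ref{spec} gives $|Y_{j+1}-Y_j|\ll R^{\delta/2}\rho_0^{n-j}S_j$.

For large $n$, a branch $g\in G_n(i)$ whose image meets $B_i$ has a unique fixed point, within $O(r_g)$ of $gy_i$. Each fixed point of $f^n$ in $B_i\cap J$ arises exactly once in this way. The function $\chi_i\ww_g$ has size $O(r_g^\sigma)$ and gradient $O(Rr_g^\sigma)$. Hence $|Z_n-Y_n|\ll S_n$. For bounded $n$ the proposition is trivial.

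Put $\nu=\max(0,\delta+\eps/2-\sigma)$. Then $\nu\le\delta/2<1$, so $\min(1,Rr_g)\le(Rr_g)^\nu$. Since $\sigma+\nu\ge\delta+\eps/2$, Bowen's formula shows that $S_j$ is at most $R^{\delta/2}$ times an exponentially small quantity in $j$. Summing over $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeta}]
Apply Proposition \ref{trace} with $\eps/2$ in place of $\eps$. It continues $\log\zeta(s,\ell)$ holomorphically to the region $\Re s>\delta/2+\eps/2$, $R>R_0$, where it is $O(R^\delta)$. Cauchy's estimate bounds its derivative.

The remaining pairs $(s,\ell)$ with $\delta/2+\eps\le\Re s\le\delta$ involve finitely many $\ell$ and a compact set of $s$. A meromorphic function has finitely many zeros and poles in such a set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Choose $\sigma_0\in(\delta/2,\delta/2+\eps)$ so that no $\zeta(\cdot,\ell)$ has a zero or pole on $\Re s=\sigma_0$. Mellin inversion, Theorem \ref{zeta} and a shift of contour give
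\begin{multline}\label{explicit}
\sum_{\hat x\in\mathcal P,\ k\ge1}\log|\lambda|\;\lambda_\theta^{k\ell}\,\Theta(|\lambda|^k/t)
=\sum_{\ell_j=\ell}m_j\tilde\Theta(s_j)t^{s_j}\\
+O\Bigl(t^{\sigma_0}\int_{\Re s=\sigma_0}(1+|s|+|\ell|)^\delta|\tilde\Theta(s)|\,|ds|\Bigr).
\end{multline}
Here $s_j$ runs over the zeros and poles to the right of the line. Those with real part below $\delta/2+\eps$ can be moved into the error term. The terms with $k\ge2$ contribute $O(t^{\sigma_0})$, because the Euler product converges for $\Re s>\delta$. Since $\delta<2$, we have $\sum_\ell|\hat\psi(\ell)|(1+|\ell|)^\delta\ll\|\psi\|_{C^3}$. Summing over $\ell$ proves (1).

For (2), let $\Theta$ decrease smoothly from $1$ on $[0,1]$ to $0$ on $[1+\eta,\infty)$. We can arrange that
\[
\tilde\Theta(s_j)=1/s_j+O(\eta),\qquad|\tilde\Theta(s)|\ll|s|^{-1}(1+\eta|s|)^{-3}.
\]
The error in \eqref{explicit} is then $O((1+|\ell|)^\delta t^{\sigma_0}\eta^{-\delta})$.

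For $\ell=0$ all terms on the left of \eqref{explicit} are non-negative. Comparing the formula at $t/(1+\eta)$ and at $t(1+\eta)$ shows that the terms with $t\le|\lambda|^k\le(1+\eta)t$ have total weight $O(\eta t^\delta+t^{\sigma_0}\eta^{-\delta})$. Choose $\eta=t^{-\delta/(2\delta+2)}$ and sum over $\ell$. We obtain
\[
\sum_{|\lambda(\hat x)|<t}\log|\lambda(\hat x)|\,\psi(\lambda_\theta(\hat x))=\sum_jm_j\hat\psi(\ell_j)\frac{t^{s_j}}{s_j}+O(t^{\delta_*+\eps}).
\]
Partial summation gives (2).
\end{proof}

\begin{thebibliography}{LNP}
\bibitem[Bo]{Bo} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).
\bibitem[BD1]{BD1} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).
\bibitem[BD2]{BD2} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018).
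\bibitem[Ch]{Ch} H. Christianson, \emph{Growth and zeros of the zeta function for hyperbolic rational maps}, Canad. J. Math. 59 (2007).
\bibitem[CD]{CD} A. Cohen and S. Dyatlov, \emph{A $1/40$ spectral gap for surfaces with $\delta=1/2$}, arXiv:2609.30261.
\bibitem[DJ]{DJ} S. Dyatlov and L. Jin, \emph{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. 354 (2017).
\bibitem[DZ]{DZ} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).
\bibitem[Fa]{Fa} F. Faure, \emph{Semiclassical origin of the spectral gap for transfer operators of a partially expanding map}, Nonlinearity 24 (2011).
\bibitem[Fu]{Fu} Y. Fu, \emph{Zeros of dynamical zeta functions for hyperbolic quadratic maps}, arXiv:2205.11408.
\bibitem[GS]{GS} R. Gao and W. Shen, \emph{Low complexity of optimizing measures over an expanding circle map}, arXiv:2206.05467.
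\bibitem[HS]{HS} W. He and N. de Saxc\'e, \emph{Linear random walks on the torus}, Duke Math. J. 171 (2022).
\bibitem[JN]{JN} D. Jakobson and F. Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. 22 (2012).
\bibitem[Lec]{Lec} G. Leclerc, \emph{Julia sets of hyperbolic rational maps have positive Fourier dimension}, Comm. Math. Phys. 397 (2023).
\bibitem[Led]{Led} F. Ledrappier, \emph{On the dimension of some graphs}, Contemp. Math. 135 (1992).
\bibitem[LNP]{LNP} J. Li, F. Naud and W. Pan, \emph{Kleinian Schottky groups, Patterson--Sullivan measures, and Fourier decay}, Duke Math. J. 170 (2021).
\bibitem[LM]{LM} M. Lyubich and Y. Minsky, \emph{Laminations in holomorphic dynamics}, J. Differential Geom. 47 (1997).
\bibitem[MS]{MS} C. McMullen and D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics III}, Adv. Math. 135 (1998).
\bibitem[Na]{Na} F. Naud, \emph{Expanding maps on Cantor sets and analytic continuation of zeta functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
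\bibitem[OW]{OW} H. Oh and D. Winter, \emph{Prime number theorems and holonomies for hyperbolic rational maps}, Invent. Math. 208 (2017), 401--440.
\bibitem[R1]{R1} D. Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent. Math. 34 (1976).
\bibitem[R2]{R2} D. Ruelle, \emph{An extension of the theory of Fredholm determinants}, Publ. Math. IH\'ES 72 (1990).
\bibitem[Sa]{Sa} P. Sarnak, \emph{The arithmetic and geometry of some hyperbolic three manifolds}, Acta Math. 151 (1983).
\bibitem[Sh]{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).
\bibitem[So]{So} L. Soares, \emph{Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay}, arXiv:2610.17276.
\bibitem[Ts]{Ts} M. Tsujii, \emph{Decay of correlations in suspension semi-flows of angle-multiplying maps}, Ergodic Theory Dynam. Systems 28 (2008).
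\end{thebibliography}

\end{document}
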